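# The central limit theorem for Euclidean minimum matching in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the length of the minimum matching of $n$ uniform points in $[0,1]^d$ is asymptotically normal, with variance asymptotic to $\sigma_d^2n^{1-2/d}$ and $\sigma_d>0$, for every $d\ge2$. This was previously known only for $d=2$. The main step concerns the locally minimal matchings of Holroyd, Janson and Wästlund: two such matchings, obtained as stationary limits of finite optimal matchings of one Poisson process, differ along at most one bi-infinite path.

## 1. Introduction

Fix $d\ge2$ and $0<\gamma\le1$, and give the edge $xy$ the cost $c(x,y)=|x-y|^\gamma$. For a finite multiset $X\subset\mathbb R^d$, let $F(X)$ be the least total cost of $\lfloor |X|/2\rfloor$ disjoint pairs from $X$. Let $\Lambda_n$ be the value of $F$ on $n$ independent uniform points of $[0,1]^d$. The classical problem is $\gamma=1$.

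### Previous results

For $\gamma=1$, the following was known.

* The mean satisfies $\mathbb E\Lambda_n\sim\beta n^{1-1/d}$; see [Y].
* Rhee [R] and Talagrand [T, §11.5] bounded the variance by $n^{1-2/d}$ times a power of $\log n$. Feng [F] recently removed the logarithms.
* Chatterjee [C2] proved fluctuation lower bounds for certain non-uniform laws. He posed the tight lower bound for uniform points in $[0,1]^d$ as his open problem (3).
* The central limit theorem is listed as open in [C1, §5]. Su [S] recently proved it **in the plane**, with a positive limiting variance.

Su's proof uses the fact that a planar box of side $L$ has boundary of the same order as its fluctuations. For $d\ge3$, the boundary $L^{d-1}$ is much larger than the fluctuation scale $L^{d/2}$. To my knowledge, neither a limit law nor convergence of the rescaled variance was known for any $d\ge3$.

### The new result

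Let $\omega$ be a Poisson process of intensity one on $\mathbb R^d$. For a cube $Q$, write $F_Q=F(\omega\cap Q)$.

**Theorem 1.** *For every $d\ge2$ and $0<\gamma\le1$ there is $\sigma\in(0,\infty)$ such that, as $n\to\infty$,*
$$
n^{2\gamma/d-1}\operatorname{Var}\Lambda_n\to\sigma^2,
\qquad
n^{\gamma/d-1/2}(\Lambda_n-\mathbb E\Lambda_n)\Rightarrow\mathcal N(0,\sigma^2).
$$
*Put $\beta=\lim_{|Q|\to\infty}\mathbb EF_Q/|Q|>0$ and $\kappa=(1-\gamma/d)\beta$. Then*
$$
\sigma^2\ge 2\int_{\mathbb R^d}(\kappa-|y|^\gamma)_+^2\,dy .
$$
*Also, $|Q|^{-1/2}(F_Q-\mathbb EF_Q)\Rightarrow\mathcal N(0,\sigma^2+\kappa^2)$ as $|Q|\to\infty$, with convergence of variances.*

The case $(d,\gamma)=(2,1)$ recovers Su's limit theorem for matching. The main new case is $d\ge3$, where the theorem also settles Chatterjee's lower-bound problem.

### Method and credit

Holroyd, Janson and Wästlund [HJW] call a perfect matching of an infinite set *minimal* if every finite set of its edges is an optimal matching of their endpoints. They construct minimal matchings as limits of finite optima, and compare two of them by switching each along an alternating path. We push this comparison to show that two limit matchings differ along at most one path (Theorem 2). One can then be changed into the other throughout a box of side $L$ at cost $o(L)$, in every dimension. This is below the scale $L^{d/2}$, and Theorem 1 follows through the Poisson chaos expansion. We do not prove, or need, uniqueness of the limit matching.

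Several other ideas have precedents.

* Newman and Stein [NS] superimposed ground states to obtain a single domain wall in planar spin glasses.
* Krishnan and Ray [KR] played a local perturbation against an invariant of a path in the monomer–dimer model. Their proof relies on monomers, which are unavailable here.
* Comparing an interface cost with bulk fluctuations is the Imry–Ma principle, made rigorous in [AW]. Selecting scales in an orthogonal expansion appears in [C3, S].
* Moving pairs of points and tracking parity along a path of cells appear in [F]. Su also passes to fixed $n$ through a window of sample sizes.

## 2. Preliminaries

Cubes are axis-parallel, $+$ denotes union of multisets, and $C$ denotes a constant that may change from line to line. We use two propositions of [HJW].

* **Local uniqueness.** Almost surely, no two distinct finite matchings of points of $\omega$ have equal cost. In particular, $\omega\cap Q$ has a unique optimal matching $M_Q$.
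* **Quasistability.** For $\gamma<1$ there is $\lambda<\infty$ such that, in any finite optimal matching $M$, distinct matched points $x,y$ satisfy $\min(|x-M(x)|,|y-M(y)|)\le\lambda|x-y|$.

We also use the Mecke formula, the mass transport principle and the chaos expansion; see [LP]. Write $D_xH=H(\omega+x)-H(\omega)$. Every $H\in L^2(\omega)$ has an orthogonal expansion in multiple Wiener–Itô integrals:
$$
H=\sum_{k\ge0}\Pi_kH,\qquad \Pi_kH=\frac{I_k(h_k)}{k!},\qquad
h_k=\mathbb E D_{x_1}\cdots D_{x_k}H,\qquad
\|\Pi_kH\|_2^2=\frac{\|h_k\|_2^2}{k!}.
$$
Conditioning on $\omega\setminus A$ multiplies $h_k$ by the indicator of $(A^c)^k$. Cauchy–Schwarz applied to the kernels gives, for a cube $S$,
$$
\Big\|\frac1{|S|}\int_S\Pi_kD_yH\,dy\Big\|_2^2
\le\frac{k+1}{|S|}\|\Pi_{k+1}H\|_2^2. \tag{1}
$$

For a finite collection $J$ of edges, let $c(J)$ be its cost and $\partial J$ its set of vertices of odd degree.

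**Lemma 1.**

(a) $F(\partial J)\le c(J)$.

(b) *If $|X|$ is odd, then $F(X)=\min_{z\in\mathbb R^d}F(X+z)$, and the minimum is attained in $X$.*

(c) $F(X+x+x)=F(X)$.

(d) *If $|\alpha|+|\tilde\alpha|$ is even, then $|F(X+\alpha)-F(X+\tilde\alpha)|\le F(\alpha+\tilde\alpha)$.*

*Proof.* The collection $J$ contains edge-disjoint paths pairing the points of $\partial J$, and $c$ is a metric. This gives (a). Part (b) follows from $F(X+z)=\min_{p\in X}\{c(z,p)+F(X-p)\}$.

For even $|X|$, let $\bar X$ be the set of points of odd multiplicity. Then $F(\bar X)\le F(X)$ by (a), and pairing repeated points gives the reverse inequality. This proves (c) for even $|X|$, and (b) extends it to odd $|X|$. Finally,
$$F(X+\alpha)=F(X+\tilde\alpha+\alpha+\tilde\alpha)\le F(X+\tilde\alpha)+F(\alpha+\tilde\alpha).\qquad\square$$

Thus a local change that preserves parity has bounded cost. We next bound the cost of moving a parity defect over a long distance. Set
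$$
r_{x,y}(X)=|F(X+x+y)-F(X)|+|F(X+x)-F(X+y)|,\qquad
\Omega(X;B)=\sup_{x,y\in B}r_{x,y}(X).
$$

**Lemma 2.** *There is a bounded function $\theta$, tending to zero at infinity, with the following properties. Let $Q$ be a cube of side $\ell\ge1$ and let $X=\omega\cap Q$.*

(a) *For $x,y\in Q$, $\|r_{x,y}(X)\|_2\le C(1+|x-y|)^{1/2}$.*

(b) *For a cube $B\subset Q$ of side $L\ge1$, $\|\Omega(X;B)\|_2\le\theta(L)L$.*

(c) *For $x\in Q$, $\|D_xF_Q\|_2\le\theta(\ell)\ell$.*

(d) $\|F_Q-\mathbb EF_Q\|_8\le C\ell^{d/2}$.

*Proof.* Partition $Q$ into congruent cubic cells with side in $[1,2]$. A *tube* $T$ is a union of distinct cells $K_1,\dots,K_m$ in which consecutive cells share a face.

We first couple Poisson processes on $T$ conditioned to have even and odd size. Sweep through the cells in order, at unit rate in volume, and put $s=|T|$. Run the two processes independently until the first time $\tau$ at which either has a point. Then
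$$
\mathbb P(\tau>t)=\frac{\cosh(s-t)}{\cosh s}\,\frac{\sinh(s-t)}{\sinh s}\le e^{-2t}\qquad(0\le t\le s).
$$
After $\tau$, both remainders are Poisson processes conditioned on the same parity, so we make them equal. The processes then differ in exactly one point, whose expected distance from $K_1$ is at most $C$.

For a fixed multiset $\alpha$, let $\bar F_\alpha(p)$ be the conditional mean of $F(X+\alpha)$ given $X\setminus T$ and $|X\cap T|\equiv p\pmod2$. Starting from this information, reveal the cells in order, obtaining a filtration $(\mathcal G_i)$.

Compare two possible contents $\xi,\tilde\xi$ of $K_i$. If their parities agree, couple the later cells identically. Otherwise use the coupling above on the later cells. By Lemma 1(d), the resulting conditional means differ by at most $C(1+|\xi|+|\tilde\xi|)$. So the $i$th martingale difference is bounded by $C(1+N_i+\mathbb E[N_i\mid\mathcal G_{i-1}])$, where $N_i=|X\cap K_i|$. Burkholder's inequality yields
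$$
\big\|F(X+\alpha)-\bar F_\alpha(|X\cap T|)\big\|_8\le C\sqrt m. \tag{2}
$$

For (a), choose a tube with $x\in K_1$, $y\in K_m$ and $m\le C(1+|x-y|)$. The coupling, run from each end in turn, gives
$$
|\bar F_{\alpha+x}(p)-\bar F_\alpha(p+1)|\le C,\qquad
|\bar F_{\alpha+y}(p)-\bar F_\alpha(p+1)|\le C .
$$
Hence $|\bar F_{x+y}(p)-\bar F_\varnothing(p)|$ and $|\bar F_x(p)-\bar F_y(p)|$ are bounded. Now apply (2).

For (b), approximate $x,y$ by points of a grid of spacing $\eta L$ in $B$. By (a) and Lemma 1(d),
$$\|\Omega(X;B)\|_2\le C(1+\eta L)+C\eta^{-2d}\sqrt L\qquad(0<\eta\le1).$$

Lemma 1(b) gives $|D_xF_Q|\le\Omega(X;Q)\le C\ell$, and (c) follows from (b).

For (d), apply (2) to a tube containing all cells. By the coupling, the two conditional means differ by at most $C\ell\le C\ell^{d/2}$. $\square$

## 3. Two limit matchings differ along at most one path

In Sections 3 and 4, let
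$$Q=[0,\ell]^d-\ell U,\qquad Q'=[0,\ell']^d-\ell'U',$$
where $U,U'$ are uniform on $[0,1]^d$ and $U,U',\omega$ are independent.

Call a function of $\omega$ and two matchings *local* if it depends on the matchings only through the partners of points in a fixed bounded set. It may depend measurably on all of $\omega$.

**Lemma 3.** *Every sequence with $\ell,\ell'\to\infty$ has a subsequence and a limit $(\omega,M,M')$ such that*
$$\mathbb Ef(\omega,M_Q,M_{Q'})\to\mathbb Ef(\omega,M,M')$$
*for every local $f$ dominated by an integrable function of $\omega$. The limit is stationary. Both $M$ and $M'$ are perfect and minimal, and their typical edge lengths have finite mean.*

*Proof.* The total Euclidean length of $M_Q$ has mean at most $C\ell^d$. For $\gamma=1$, this follows from the standard bound $F(X)\le C\ell|X|^{1-1/d}$ for $X\subset Q$ [Y]. For $\gamma<1$, quasistability shows that the points with edges longer than $\lambda t$ are $t$-separated. There are at most $C(\ell/t)^d$ of them, and we integrate over $t\ge1$.

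Averaging over $U$, for bounded $B$ we obtain
$$
\mathbb E\sum_{x\in\omega\cap B,\ x\text{ matched}}|x-M_Q(x)|\le C|B|.
$$
Likewise, the probability that $B$ contains a point of $\omega$ unmatched by $M_Q$ tends to zero.

Enumerate $\omega$ by distance from the origin, and encode a matching by the indices of partners. These indices are tight, so a subsequence converges in law jointly with $\omega$. The law of $\omega$ is fixed, so approximation in $L^1$ extends the convergence to the stated functions $f$.

Perfectness, the bound on mean length, and optimality of finite sets of edges pass to the limit. A fixed translation changes the law of $(\omega,Q,Q')$ by $o(1)$ in total variation, which gives stationarity. $\square$

Fix such a limit, and let $\Gamma=M\triangle M'$.

**Theorem 2.** *Almost surely, $\Gamma$ is empty or is a single bi-infinite path.*

For a finite edge set $J\subset\Gamma$, put $A(J)=c(J\cap M')-c(J\cap M)$. We claim that
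$$|A(J)|\le F(\partial J). \tag{3}$$
Let $Y$ consist of the vertices of $J$ and their $M$-partners. By minimality, switching $M|_Y$ along $J$ gives an edge set of cost $F(Y)+A(J)$. Its odd vertices are $Y\triangle\partial J$. Lemma 1 therefore gives
$$F(Y)+A(J)\ge F(Y\triangle\partial J)\ge F(Y)-F(\partial J).$$
Switching $M'$ instead proves the other half of (3).

By (3) and local uniqueness, $\Gamma$ has no cycles. Each of its vertices has degree two, so it is a disjoint union of bi-infinite alternating paths.

For a vertex $x$ of $\Gamma$, write $p=M(x)$ and $p'=M'(x)$, and set
$$
\zeta_x=c(x,p')-c(x,p),\qquad
\Xi_x=\big(\omega-x,\ p,\ p',\ M\setminus\{xp\},\ M'\setminus\{xp'\}\big).
$$
Thus $\Xi_x$ records everything except the position of $x$.

**Lemma 4.** *For every measurable real function $\Psi$, almost surely no vertex $x$ of $\Gamma$ satisfies $\zeta_x=\Psi(\Xi_x)$.*

*Proof.* Fix a cube $B$ and define
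$$
\eta(\varepsilon)=\mathbb E\sum_{\substack{p,p'\in\omega\cap B\\p\ne p'}}\ \sup_{s\in\mathbb R}\
\big|\{x\in B:|c(x,p')-c(x,p)-s|\le\varepsilon\}\big|.
$$
The function $c(\cdot,p')-c(\cdot,p)$ is analytic and nonconstant on the connected set $\mathbb R^d\setminus\{p,p'\}$. Its level sets are therefore null, so each supremum tends to zero with $\varepsilon$. By dominated convergence, $\eta(\varepsilon)\to0$.

In the finite system, $M_Q\setminus\{xp\}$ is the optimal matching of $(\omega\cap Q)-x-p$, and similarly for $Q'$. Hence the finite-system version of $\Xi_x$ is a function of $(\omega-x,p,p',Q,Q')$. Sum over the possible $p,p'$ and apply the Mecke formula to $x$. For any $\Psi$, this gives
$$
\mathbb E\,\#\{x\in\omega\cap B:\ p,p'\in B,\ p\ne p',\ |\zeta_x-\Psi(\Xi_x)|\le\varepsilon\}\le\eta(\varepsilon).
$$
For local $\Psi$, this bound passes to the limit by Lemma 3.

In the limit, let $\nu$ be the finite intensity measure of the pairs $(x,\Xi_x)$ with $x,p,p'\in B$ and $p\ne p'$. Every measurable $\Psi$ is a limit in $\nu$-measure of local functions of $\Xi_x$. Hence $\nu(\zeta=\Psi)\le\eta(\varepsilon)$ for every $\varepsilon>0$. Let $\varepsilon\downarrow0$ and $B\uparrow\mathbb R^d$. $\square$

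For a path $P$ of $\Gamma$, define
$$
\Phi(P)=\sup_{I}\ \inf_{J}\ \{A(J)+F(\partial J)\}.
$$
Here $I$ ranges over finite segments of $P$, and $J$ over finite edge sets with $I\subset J\subset\Gamma$. By (3), $\Phi(P)\in[0,\infty]$.

**Lemma 5.** *Almost surely, $\Phi(P)=\infty$ for every path $P$ of $\Gamma$.*

*Proof.* Let $P_x$ be the path through $x$. We first show that $\Phi(P_x)$ is almost surely a function of $\Xi_x$.

Put $f(x)=e^{-\Phi(P_x)}$ on vertices of $\Gamma$, and $f(x)=0$ elsewhere on $\omega$. The map $T=M'\circ M$ is a translation-equivariant bijection of $\omega$. By mass transport, re-rooting at $T0$ preserves the Palm law $\mathbb P^0$. On $\Gamma$, the map $T$ moves two steps along a path. In particular $f\circ T=f$.

By martingale convergence, there are translation-covariant functions $f_j(y)$ with $\mathbb E^0|f_j(0)-f(0)|\le2^{-j}$, where $f_j(y)$ depends only on the points and the edges of $M,M'$ contained in a ball of some radius $R_j$ about $y$. Each path eventually leaves every bounded set. We can therefore choose $m_j\ge1$ with
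$$\mathbb P^0(0\text{ is a vertex of }\Gamma,\ |T^{m_j}0|\le R_j)\le2^{-j}.$$
By Borel–Cantelli, almost surely every vertex $x$ of $\Gamma$ satisfies
$$f(x)=\lim_j f_j(T^{m_j}x),$$
and the ball used to evaluate $f_j(T^{m_j}x)$ eventually excludes $x$. The point $T^{m_j}x$ can be found from $\Xi_x$ by following the path from $p$. This proves the assertion.

On the other hand, the infimum defining $\Phi$ increases with $I$. We may thus require $I$ to contain both edges at $x$. For $J\supset I$, put $J^\circ=J\setminus\{xp,xp'\}$. Then
$$A(J)=\zeta_x+A(J^\circ),\qquad \partial J=\partial J^\circ\triangle\{p,p'\}.$$
Hence $\Phi(P_x)-\zeta_x$ is also a function of $\Xi_x$. Wherever $\Phi(P_x)$ is finite, subtraction recovers $\zeta_x$ from $\Xi_x$. Lemma 4 excludes this. $\square$

*Proof of Theorem 2.* Suppose that $\Gamma$ has at least two paths with positive probability. Call two points on different paths a *link* if the cost of joining them is at most $b$. Fix $b$ so large that links exist with positive probability.

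Call a segment *blocking* if every finite $J\subset\Gamma$ containing it has $F(\partial J)>2db$. By Lemma 5 and (3), each path contains a blocking segment.

In fact, each half-path contains one. Otherwise the maximal half-paths containing none would single out one or two vertices of an infinite path. Sending unit mass to these from every vertex of the path would contradict mass transport.

Consequently, for some deterministic $m$, with positive probability there is a link such that all four $m$-edge segments starting at its endpoints are blocking. Consider only such links. Say that two of them *conflict* if they have endpoints on the same path at most $m$ steps apart. Each link has finitely many conflicts. Assign independent uniform labels, and keep the links whose labels are smaller than those of all conflicting links. The kept links are vertex-disjoint and form a stationary process of positive intensity.

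Form a multigraph $G_R$ whose vertices are the paths meeting $[0,R]^d$ and whose edges are the kept links inside this cube. It has no loops. Each of its vertices accounts for an edge of $M\cup M'$ leaving the cube. The mean number of vertices is therefore at most
$$dR^{d-1}\,\mathbb E^0\big(|M(0)|+|M'(0)|\big).$$
By the ergodic theorem and Markov's inequality, there are $a,C>0$ such that, for all large $R$, with positive probability $G_R$ has at least $aR^d$ edges and at most $CR^{d-1}$ vertices.

For large $R$, such a multigraph has a cycle of length at most $2d$, where parallel edges count as a cycle of length two. This is the Moore bound. Indeed, it has a subgraph of minimum degree at least $aR/C$. Without a short cycle, the nonbacktracking walks of length $d$ from one vertex of that subgraph would have at least $(aR/C-1)^d>CR^{d-1}$ distinct endpoints.

On each path in this cycle, take the segment between the endpoints of its two links, and let $J$ be the union of these segments. Each segment has more than $m$ edges, so $J$ contains a blocking segment. But the links of the cycle match $\partial J$ at cost at most $2db$. This is a contradiction. $\square$

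**Corollary 6.** *Fix a cube $B$. With probability tending to one as $\ell,\ell'\to\infty$, all points of $\omega\cap B$ are matched in both $M_Q$ and $M_{Q'}$, and there is $J\subset M_Q\triangle M_{Q'}$ such that:*

* *$J$ is empty or is a path with both endpoints in $B$;*
* *for all but at most two points $x\in\omega\cap B$, the only edge at $x$ in $M_Q\triangle J$ is its $M_{Q'}$-edge.*

*Proof.* In any limit, take the segment of $\Gamma$ between its first and last vertices in $B$, or the empty set if there are none. The existence of such a $J$ inside $[-R,R]^d$ is a local event, and its limiting probability tends to one as $R\to\infty$. Apply Lemma 3 to every subsequence. $\square$

## 4. Chaos of bounded order forgets the boundary

Fix finite multisets $\alpha,\tilde\alpha$ with $|\alpha|+|\tilde\alpha|$ even, and put
$$\Delta_Q=F((\omega\cap Q)+\alpha)-F((\omega\cap Q)+\tilde\alpha).$$
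This is bounded by Lemma 1(d). Chaos projections and their norms are taken with $Q,Q'$ fixed.

**Proposition 7.** *For every $k\ge0$,*
$$\mathbb E\|\Pi_k(\Delta_Q-\Delta_{Q'})\|_2^2\to0\qquad\text{as }\ell,\ell'\to\infty.$$

*Proof.* Let $K=(-r/2,r/2)^d$ contain $\alpha$ and $\tilde\alpha$, and let $L$ be a large multiple of $r$. We always let $\ell,\ell'\to\infty$ before $L\to\infty$. We work on the event $[-2L,2L]^d\subset Q\cap Q'$ and set the quantities below to zero off it. This event is independent of $\omega$, and its probability tends to one.

Write $G(\omega)=F_Q-F_{Q'}$. For a finite tuple $\xi$ of points of $K$, define
$$
h^L(\xi)=\mathbb E\big[G((\omega\setminus K)+\xi)\ \big|\ Q,Q',\ \omega\setminus[-L,L]^d\big].
$$
Steps 1–3 show that, for every $q\ge1$ and $\psi\in C_c^\infty(K^q;\mathbb R^{dq})$,
$$
\lim_{L\to\infty}\limsup_{\ell,\ell'\to\infty}
\mathbb E\Big|\int_{K^q}h^L\operatorname{div}\psi\Big|=0. \tag{4}
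$$
In these steps, constants may depend on $r,q,\psi$.

**Step 1: a perturbation.** Tile $B=[0,L]^d$, up to null sets, by $m=(L/r)^d$ translates $K_i$ of $K$, and identify each with $K$. Let $\mathcal H=\sigma(Q,Q',\omega\setminus B)$ and set
$$h_i(\xi)=\mathbb E[G((\omega\setminus K_i)+\xi)\mid\mathcal H],\qquad \xi\in K_i^q.$$
Choose $\mathcal H$-measurable signs $s_i$ with $s_i\int h_i\operatorname{div}\psi\le0$.

Call $K_i$ *active* if it contains exactly $q$ points. List these points in uniformly random order as $\xi$, and give them the velocities $s_i\psi(\xi)$. All other points have velocity zero. Denote the velocity of $x$ by $v(x)$, and put
$$X=\omega\cap Q,\qquad X'=\omega\cap Q',\qquad X^t=\{x+tv(x):x\in X\}.$$

Let $u(x)$ be the gradient at $x$ of the cost of its $M_Q$-edge, or zero if $x$ is unmatched. Define $u'(x)$ from $M_{Q'}$ in the same way, and set
$$S=\sum_{x\in\omega\cap B} v(x)\cdot(u(x)-u'(x)).$$
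Let $\delta(x)$ be the minimum of $1$ and the distance from $x$ to $\omega-x$, and put $W=\sum_{x\in\omega\cap B}\delta(x)^{\gamma-2}$. Then $|S|\le CW$. Also $\mathbb EW\le Cm$, because $2-\gamma<d$.

As a function of the points in an active cell, $F_Q$ is a minimum of finitely many $W^{1,1}$ functions, and its gradient is given almost everywhere by $u$. The same holds for $F_{Q'}$ and $u'$. Integration by parts gives
$$
\mathbb ES=\frac{e^{-r^d}}{q!}\sum_{i=1}^m\mathbb E\Big|\int h_i\operatorname{div}\psi\Big|. \tag{5}
$$

**Step 2: two trial matchings.** Concavity of $s\mapsto s^{\gamma/2}$ gives, for $e\ne0$,
$$|e+w|^\gamma\le|e|^\gamma+\gamma|e|^{\gamma-2}e\cdot w+|e|^{\gamma-2}|w|^2. \tag{6}$$
Let $0<t\le1$. Using the pairs of $M_Q$ to match $X^{-t}$ yields
$$F(X^{-t})\le F(X)-t\sum v\cdot u+Ct^2W. \tag{7}$$

Suppose that the event in Corollary 6 holds. If $J$ has endpoints $a,b$, Lemma 1 gives
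$$F(X'+a+b)\le c(M_{Q'}\triangle J)=F(X')-A(J),$$
where now $A(J)=c(J\cap M_{Q'})-c(J\cap M_Q)$. Thus $A(J)\le\Omega(X';B)$, and
$$c(M_Q\triangle J)\le F(X)+\Omega(X';B).$$
Move each vertex $x$ of $M_Q\triangle J$ to $x^t=x+tv(x)$. For small $t$, points stay in their cells. By Lemma 1, the moved edge set has cost at least
$$F(X^t+a^t+b^t)\ge F(X^t)-\Omega(X^t;B).$$
Both bounds involving $\Omega$ also hold when $J$ is empty.

Now apply (6) to the edges of $M_Q\triangle J$. At all but two points of $B$, the linear term is $t\,v\cdot u'$. The exceptions contribute at most $Ct\sqrt W\le C(1+t^2W)$. Therefore
$$F(X^t)\le F(X)+t\sum v\cdot u'+\Omega(X';B)+\Omega(X^t;B)+C(1+t^2W).$$
Adding (7), we obtain
$$
tS\le 2F(X)-F(X^t)-F(X^{-t})+\Omega(X';B)+\Omega(X^t;B)+C(1+t^2W). \tag{8}
$$
Both sides are always bounded in absolute value by $C(L+W)$, an integrable variable that does not depend on $\ell,\ell'$. By Corollary 6, (8) therefore holds in expectation, up to an error tending to zero as $\ell,\ell'\to\infty$.

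**Step 3: change of measure.** Take $t=s/\sqrt m$ with $0<s\le1$. For large $L$, the maps $\mathrm{id}\pm t\psi$ are diffeomorphisms of $K^q$.

Condition on $\mathcal H$, the set of active cells, and the contents of the other cells. The active tuples are then independent and uniform. The law of $X^t$ has a density $\rho_t=\prod_i\rho_{i,t}$ relative to that of $X$, where the product is over active cells and, uniformly,
$$\rho_{i,t}=1-ts_i\operatorname{div}\psi+O(t^2).$$
In the conditional $L^2$ space, put
$$a_i=\|\rho_{i,t}-1\|^2,\qquad b_i=\|\rho_{i,-t}-1\|^2,\qquad e_i=\langle\rho_{i,t}-1,\rho_{i,-t}-1\rangle.$$
Each is $O(t^2)$, while $a_i+b_i+2e_i=O(t^4)$. Since $mt^2\le1$, we have $\|\rho_t\|\le C$ and
$$
\|\rho_t+\rho_{-t}-2\|^2=\prod(1+a_i)+\prod(1+b_i)+2\prod(1+e_i)-4\le Cm^2t^4=Cs^4.
$$

Resampling one active tuple changes $F(X)$ by at most $C$. By the Efron–Stein inequality, the conditional variance of $F(X)$ is at most $Cm$. Since $\rho_t+\rho_{-t}-2$ has mean zero, Cauchy–Schwarz gives
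$$|\mathbb E[F(X^t)+F(X^{-t})-2F(X)]|\le Cs^2\sqrt m.$$
Cauchy–Schwarz and Lemma 2(b) also give $\mathbb E\,\Omega(X^t;B)\le C\theta(L)L$. Dividing (8) by $tm$, we find
$$
\limsup_{\ell,\ell'\to\infty}\frac{\mathbb ES}{m}\le Cs+\frac{C(1+\theta(L)L)}{s\sqrt m}.
$$
Here $\sqrt m\ge L/r$, because $d\ge2$. Letting $L\to\infty$ and then $s\to0$ shows that the average of the summands in (5) tends to zero.

Translate $K_i$ to $K$. This moves $B$ into $[-L,L]^d$ and changes the law of $(\omega,Q,Q')$ by $o(1)$ in total variation. The integrals in (4) and (5) are bounded, by Lemma 1(d) and $\int\operatorname{div}\psi=0$. Conditional Jensen therefore gives
$$\mathbb E\Big|\int h^L\operatorname{div}\psi\Big|\le\mathbb E\Big|\int h_i\operatorname{div}\psi\Big|+o(1).$$
Averaging over $i$ proves (4).

**Step 4: compactness.** By Lemma 1(d),
$$|h^L(\xi)-h^L(\tilde\xi)|\le2\sum_{j=1}^qc(\xi_j,\tilde\xi_j).$$
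Modulo constants, the functions satisfying this bound form a compact set in the uniform norm. A function that annihilates every $\operatorname{div}\psi$ is constant. Hence, for each $\varepsilon>0$, sufficiently small integrals against finitely many test fields force the oscillation to be below $\varepsilon$. By (4), the oscillation of $h^L$ on $K^q$ tends to zero in probability, in our order of limits, for every $q$.

Put $H=\Delta_Q-\Delta_{Q'}$ and $A_{r,L}=[-L,L]^d\setminus K$. Then
$$\mathbb E[H\mid Q,Q',\omega\setminus A_{r,L}]=h^L((\omega\cap K)+\alpha)-h^L((\omega\cap K)+\tilde\alpha).$$
By Lemma 1(c), we may add doubled points to make the two tuples equally long. Since $H$ is bounded and $|\omega\cap K|$ has a fixed law, it follows that
$$
\lim_{L\to\infty}\limsup_{\ell,\ell'\to\infty}
\mathbb E\Big[\mathbb E[H\mid Q,Q',\omega\setminus A_{r,L}]^2\Big]=0. \tag{9}
$$

**Step 5: disjoint annuli.** Statement (9) holds for every large $r$. Given $\varepsilon>0$, we can therefore choose successively $k+1$ disjoint annuli $A_0,\dots,A_k$, for each of which the upper limit in (9) is at most $\varepsilon$. Every $k$-tuple of points avoids one of them. The kernel formula for conditional expectation gives
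$$\mathbb E\|\Pi_kH\|_2^2\le\sum_{i=0}^k\mathbb E\Big[\mathbb E[H\mid Q,Q',\omega\setminus A_i]^2\Big].$$
The upper limit is at most $(k+1)\varepsilon$, and $\varepsilon$ is arbitrary. $\square$

## 5. The Poisson central limit theorem

Let $Q$ have side $\ell$ and volume $V=\ell^d$. Put $X=\omega\cap Q$, and let $f_k^Q$ be the chaos kernels of $F_Q$. Define
$$R^Q_{x,y}=[F(X+x+y)-F(X)]+[F(X+x)-F(X+y)].$$
Then $|R^Q_{x,y}|\le r_{x,y}(X)\le2c(x,y)$. For $x,y\in Q$ we have the identity
$$2D_xF_Q=R^Q_{x,y}-D_yD_xF_Q. \tag{10}$$
It lets us control the addition of one point through changes that preserve parity.

### High orders are negligible

For $x\in Q$, put $b_j(x)^2=\sum_{k<j}\|\Pi_kD_xF_Q\|_2^2$. For an integer $1\le j\le V$, average (10) over $y$ in a subcube of $Q$ of volume $j$ containing $x$. Lemma 2(a) and (1) give
$$2b_j(x)\le Cj^{1/(2d)}+b_{j+1}(x).$$
Iterate up to $\lfloor V\rfloor$, and bound the last term by $C\ell$ using Lemma 2(c). This yields
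$$b_j(x)^2\le Cj^{1/d}\qquad(1\le j\le V/2). \tag{11}$$

In the integrand below, sum (11) over dyadic ranges for $k<V/4$, and use Lemma 2(c) for $k\ge V/4$. We obtain
$$
\frac1V\sum_{k>j}\|\Pi_kF_Q\|_2^2
=\frac1V\int_Q\sum_{k\ge j}\frac{\|\Pi_kD_xF_Q\|_2^2}{k+1}\,dx
\le Cj^{1/d-1}+4\theta(\ell)^2\ell^{2-d}. \tag{12}
$$
The right side tends to zero as $\ell\to\infty$ and then $j\to\infty$.

### Each kernel converges

Take the random cubes $Q,Q'$ of Section 3. Average (10), with $x=0$, over $y$ in a fixed cube $S$ centred at the origin. On the event $S\subset Q$, (1) and (11) give, for large $\ell$,
$$\Big\|2\Pi_kD_0F_Q-\frac1{|S|}\int_S\Pi_kR^Q_{0,y}\,dy\Big\|_2\le C_k|S|^{-1/2}.$$
The complementary event has vanishing probability, and (11) still bounds $\|\Pi_kD_0F_Q\|_2$ there.

Proposition 7 applies to both brackets in $R^Q_{0,y}$. Use bounded convergence in $y$, and then let $|S|\to\infty$. This gives
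$$\mathbb E\|\Pi_k(D_0F_Q-D_0F_{Q'})\|_2^2\to0.$$
For independent random elements $Y,Y'$ of a Hilbert space,
$$\mathbb E\|Y-Y'\|^2=\mathbb E\|Y-\mathbb EY\|^2+\mathbb E\|Y'-\mathbb EY'\|^2+\|\mathbb EY-\mathbb EY'\|^2.$$
Hence, for each $k\ge1$, the kernel $f_k^Q(0,\cdot)$ converges in mean square to a deterministic $\kappa_k\in L^2((\mathbb R^d)^{k-1})$. Here $\kappa_1$ is a number.

Equivalently, for the deterministic cube $Q=[0,\ell]^d$,
$$
\big\|f_k^Q(x_1,\dots,x_k)-\mathbf 1_Q(x_1)\,\kappa_k(x_2-x_1,\dots,x_k-x_1)\big\|_2^2=o(V). \tag{13}
$$
By (12) and (13),
$$\frac{\operatorname{Var}F_Q}{V}\to\kappa_1^2+\sigma^2,\qquad
\sigma^2:=\sum_{k\ge2}\frac{\|\kappa_k\|_2^2}{k!}<\infty.$$

### Gaussian limit

In (13), approximate $\kappa_k$ by a bounded function of compact support, and replace $Q$ by $[0,\lfloor\ell\rfloor]^d$. Since $\|I_k(g)\|_2^2\le k!\|g\|_2^2$, this approximates $V^{-1/2}\Pi_kF_Q$ arbitrarily well in $L^2$ for large $\ell$.

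Split the resulting integral according to the unit cube containing $x_1$. It becomes a sum of a stationary, finitely dependent, square-integrable random field. The central limit theorem for such fields [Ro] applies jointly to finitely many orders $k$, and different orders are uncorrelated. By (12), the remaining orders can be discarded.

Let $N=|\omega\cap Q|$. By (13), $\Pi_1F_Q=\kappa_1(N-V)+o(\sqrt V)$ in $L^2$. We conclude that
$$
\left(\frac{F_Q-\mathbb EF_Q-\kappa_1(N-V)}{\sqrt V},\ \frac{N-V}{\sqrt V}\right)
\Rightarrow\mathcal N(0,\sigma^2)\otimes\mathcal N(0,1). \tag{14}
$$

### The variance is positive

Put $\mu(V)=\mathbb EF_Q$. At intensity $s$, the mean cost in $Q$ is $s^{-\gamma/d}\mu(sV)$. Differentiating the Poisson series at $s=1$ gives
$$V\mu'(V)-\frac\gamma d\mu(V)=\int_Qf_1^Q=(\kappa_1+o(1))V.$$
Thus $(V^{-\gamma/d}\mu(V))'=(\kappa_1+o(1))V^{-\gamma/d}$. Integration shows that $\mu(V)/V\to\beta$, where $\kappa_1=(1-\gamma/d)\beta=\kappa$.

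Every point at distance at least one from all others, apart from a possible unmatched point, contributes at least $1/2$ to the cost. Hence $\beta>0$.

Taking expectations in (10) gives $f_2^Q(x,y)\le2c(x,y)-2f_1^Q(x)$ for $x,y\in Q$. By (13),
$$\kappa_2(y)\le-2(\kappa-|y|^\gamma)\quad\text{for almost every }y.$$
Therefore
$$\sigma^2\ge\tfrac12\|\kappa_2\|_2^2\ge2\int(\kappa-|y|^\gamma)_+^2\,dy>0.$$
This proves the lower bound and the Poisson assertions of Theorem 1.

## 6. A fixed number of points

Let $Q$ have volume $n$, and let $Y_1,Y_2,\dots$ be independent and uniform in $Q$. Let $N$ be an independent Poisson variable of mean $n$, and put
$$Z_m=\frac{F(\{Y_1,\dots,Y_m\})-\mu(n)}{\sqrt n}.$$

**Comparing nearby sample sizes.** Partition $Q$ into $q\le n$ congruent cubic cells with side in $[1,2]$. For $0\le k\le\sqrt n$, add $k$ independent pairs to $Y_1,\dots,Y_n$. Each pair consists of two independent uniform points in one uniformly chosen cell. By Lemma 1(d), this changes $F$ by at most $Ck$.

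After a uniform relabelling, the enlarged sample has density
$$\rho=\mathbb E_\pi\prod_{ij\in\pi}q\,\mathbf 1\{\text{points }i,j\text{ lie in the same cell}\}$$
relative to $n+2k$ independent uniform points. Here $\pi$ is a uniform set of $k$ disjoint pairs of indices. For an independent copy $\pi'$,
$$\mathbb E\rho^2=\mathbb E\,q^{\#\{\text{cycles of }\pi\cup\pi'\}},$$
where a shared pair counts as a cycle.

Reveal the pairs of $\pi'$ one at a time. At each step at least $n+2$ indices are available. At most $k$ available pairs close a cycle, since each path that can be closed contains a pair of $\pi$. The conditional probability of closing a cycle is thus at most $2k/n^2$. Consequently,
$$\mathbb E\rho^2\le(1+2kq/n^2)^k\le e^{2k^2/n}. \tag{15}$$
In particular, $\mathbb E|\rho-1|\le Ck/\sqrt n$. For any $1$-Lipschitz $\varphi$ with $|\varphi|\le1$, it follows that
$$|\mathbb E\varphi(Z_n)-\mathbb E\varphi(Z_{n+2k})|\le Ck/\sqrt n. \tag{16}$$

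**Convergence in law.** Let $N^*\in\{N,N+1\}$ have the parity of $n$. Lemma 2(c) gives
$$\|Z_{N^*}-Z_N\|_2\le\theta(n^{1/d})\,n^{1/d-1/2}\to0.$$
Fix $0<\delta<1$ and let $E_\delta=\{n\le N\le n+\delta\sqrt n\}$. Its probability has a positive limit. Averaging (16) over the conditional law of $N^*$ gives
$$\big|\mathbb E\varphi(Z_n)-\mathbb E[\varphi(Z_N)\mid E_\delta]\big|\le C\delta+o(1).$$
By (14), conditionally on $E_\delta$, the variable $Z_N-\kappa(N-n)/\sqrt n$ converges in law to $\mathcal N(0,\sigma^2)$. On $E_\delta$, the subtracted term lies in $[0,\kappa\delta]$. Letting $n\to\infty$ and then $\delta\to0$ proves that $Z_n\Rightarrow\mathcal N(0,\sigma^2)$.

**Convergence of moments.** Lemma 2(d) gives $\mathbb EZ_N^8\le C$. The probability that $N=n+2k$ for some $0\le k\le\sqrt n$ is bounded below. So some such $k$ satisfies $\mathbb EZ_{n+2k}^8\le C$. The enlarged sample, Cauchy–Schwarz and (15) now give
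$$\mathbb EZ_n^4\le C+C(\mathbb E\rho^2)^{1/2}(\mathbb EZ_{n+2k}^8)^{1/2}\le C.$$
Hence $\mathbb EZ_n\to0$ and $\operatorname{Var}Z_n\to\sigma^2$.

Finally, $F(\{Y_1,\dots,Y_n\})$ has the law of $n^{\gamma/d}\Lambda_n$. This completes the proof of Theorem 1. $\square$
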